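\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times,parskip,hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{mconstruction}[lemma]{Main Construction}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\Dol}{\mathfrak D}\newcommand{\fr}{\mathsf e}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\df}{def}\DeclareMathOperator{\Fr}{Fr}

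\begin{document}
\title{Hypertoric uniformisation of Lagrangian fibrations and the number $24(n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the germs of projective Lagrangian fibrations with unipotent monodromy, in every dimension and over points of every codimension. They are hypertoric Hitchin systems deformed by a holomorphic prepotential, and they are exactly the germs with semi-log-canonical central fibre. Their Tamagawa numbers are given by the Kirchhoff polynomial of a matroid. We then bound the locus where a Lagrangian fibration over $\P^n$ fails to be of this form. Its components have codimension one or two, and its degree is at most $24(n+1)$. If it contains no divisor, its degree, counted with positive integer multiplicities, is exactly $24(n+1)$.
\end{abstract}
\tableofcontents

\section{Introduction}

By Kodaira's work \cite{Kod}, a fibre of an elliptic K3 surface has unipotent monodromy precisely if it is of type $I_m$. A neighbourhood of such a fibre is a Tate curve, and the Euler numbers of all singular fibres add up to $24$. For Lagrangian fibrations of higher dimension, the fibres over general points of the discriminant have been classified by Matsushita, Hwang--Oguiso and Kim \cite{Mat01,HO09,Kim}. The present article concerns the deeper strata.

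Hausel and Proudfoot built integrable systems out of Tate curves and a graph. Groechenig--McBreen \cite{GM} gave an algebraic construction of these \emph{hypertoric Hitchin systems}, and showed that the $p$-adic volumes of their fibres are governed by Kirchhoff polynomials. So far they have served as cohomological models for the Hitchin system near a nodal spectral curve \cite{DMS}. Our first result says that, once a holomorphic parameter is added, they are the actual local models of \emph{all} Lagrangian fibrations with unipotent monodromy.

\begin{mconstruction}\label{con}
Let $N$ be a lattice of rank $n$ with dual $M$, and let $T=N\otimes\C^*$. Choose:
\begin{enumerate}
\item[(i)] a sublattice $Y\subset M$ of finite index, and an alternating form $\alpha$ on $M_\Q$ with $2\alpha(Y,Y)\subset\Z$;
\item[(ii)] a locally finite $Y$-periodic arrangement $\cA$ of rational affine hyperplanes in $M_\R$, with positive integer multiplicities. We index the parallel classes by $e\in E$. We write $u_e\in N$ for a primitive normal, and $\rho_e$ for the average number of hyperplanes, with multiplicity, per unit interval of values of $u_e$;
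\item[(iii)] a holomorphic germ $\Phi$ at $0\in M_\C$ with $\Im\Hess\Phi(0)$ positive definite on $\bigcap_e u_e^\perp\subset M_\R$.
\end{enumerate}
For $a\in M_\C$ put $z_e=\langle u_e,a\rangle$ and
$$\mathcal F=\Phi+\frac1{4\pi i}\sum_e\rho_e\,z_e^2\left(\log z_e-\tfrac32\right).$$
The hypertoric variety of $\cA$, restricted to a small ball $B\ni0$ in $M_\C$, has a quotient by $Y$ which is a Lagrangian fibration $\Dol(\cA,\Phi)\to B$. Where all $z_e\neq0$, its fibre is $T/q^Y$ with $q^y=\exp 2\pi i\,(\Hess\mathcal F+\alpha)y$.
\end{mconstruction}

We suppress $Y$ and $\alpha$ from the notation. The spaces of \cite{GM} correspond to $Y=M=H_1(\Gamma,\Z)$, $\alpha=0$, $\Phi=0$, and the hyperplanes $\langle[e],x\rangle\in\eta_e+\Z$ attached to the edges of a graph $\Gamma$.

Our Lagrangian fibrations $\pi\colon(X,\sigma)\to B$ are projective with smooth base, and $X$ may have symplectic singularities (Definition \ref{def:lag}). Given local coordinates $b_j$ on $B$, the \emph{volume} of a smooth fibre is $V(b)=\int_{X_b}|\sigma^n/db_1\cdots db_n|^2$. It is the archimedean counterpart of the volume computed in \cite{GM}.

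\begin{theorem}[Main theorem]\label{main}
For a Lagrangian fibration $\pi\colon X\to B$ and a point $0\in B$, the following are equivalent.
\begin{enumerate}
\item[(a)] The local monodromy group at $0$ is unipotent.
\item[(b)] Over a neighbourhood of $0$, the fibration and its symplectic form are isomorphic to some $\Dol(\cA,\Phi)$.
\item[(c)] The scheme-theoretic fibre $X_0$ is semi-log-canonical.
\item[(d)] Along some holomorphic arc $\gamma(s)$ with $\gamma(0)=0$, not contained in the discriminant, $V$ is bounded by a power of $|\log|s||$.
\end{enumerate}
\end{theorem}

We call such a point \emph{semistable}. Nothing is assumed about the discriminant, the type of the polarisation, or the existence of a section. The proof is completed in Subsection \ref{sub:arr}. In Corollary \ref{cor:kir} we deduce that a smooth symplectic model exists exactly when the vanishing cycles $u_e$ form a unimodular system, and we extend the Kirchhoff formula to all semistable points.

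Our second result says that over projective space the hypertoric description fails only on a set of universally bounded degree. The base of a Lagrangian fibration on a projective hyperk\"ahler manifold is $\P^n$, by \cite{Hwa} when it is smooth and by \cite{OAI} in general.

\begin{theorem}[Counting the remaining fibres]\label{global}
Let $\pi\colon X\to\P^n$ be a Lagrangian fibration with $n\ge2$, and let $Z\subset\P^n$ be the set of points which are not semistable.
\begin{enumerate}
\item[(i)] Every irreducible component of $Z$ has codimension one or two.
\item[(ii)] If $Z_i$ is the union of the components of codimension $i$, then
$$4\deg Z_1+\deg Z_2\le 24(n+1).$$
\item[(iii)] Suppose that $Z_1=\emptyset$, and let $S$ be a general plane. The local Chern numbers $\kappa_x$ of Definition \ref{def:kappa} are positive integers, and
$$\sum_{x\in Z\cap S}\kappa_x=24(n+1).$$
\end{enumerate}
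In particular $Z$ is never empty.
\end{theorem}

The bound depends neither on the deformation type nor on the polarisation, and it is attained (Example \ref{ex:72}). Sawon \cite{Saw19} conjectures that $Z_1=\emptyset$ for a very general fibration on a hyperk\"ahler manifold; see \cite{KOS} for recent progress. We do not address this conjecture, nor do we classify the fibres over $Z$.

The closest predecessor of Theorem \ref{main} is the theorem of Hwang--Oguiso \cite{HO10}. It determines the period map at a general point of the discriminant, for smooth $X$ with principally polarised stable fibres. The logarithmic prepotential is familiar from Seiberg--Witten theory, and we derive it from the cubic condition of Donagi--Markman \cite{DM}. The quotient construction and the use of theta series go back to Mumford \cite{Mum} and Alexeev \cite{Ale02}. Degenerations attached to regular matroids are studied in \cite{EGS}. Over a curve, Koll\'ar \cite[Theorem 42]{Kol} relates semiabelian reduction to the singularities of minimal models.

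The numerical results closest to Theorem \ref{global} count singular fibres on a general line \cite{Saw08,FWZ}. We work on a plane instead, with local second Chern classes in the spirit of Wahl \cite{Wah} and Langer \cite{Lan}. The integrality of $\kappa_x$ is a local version of the Frobenius argument which bounds the order of the Chern classes of de Rham bundles; see \cite{EG} and \cite[\S3]{Moo}.

\section{A construction of hypertoric Hitchin systems with prepotential}

We work with complex analytic spaces. Elements of $N_\C\otimes N_\C$ are viewed both as bilinear forms on $M$ and as maps $M\to N_\C$.

\begin{definition}\label{def:lag}
Let $(X,\sigma)$ be a normal space of dimension $2n$ with symplectic singularities. A \emph{Lagrangian fibration} is a projective surjection $\pi\colon X\to B$ with connected fibres onto an $n$-dimensional manifold, such that
\begin{itemize}
\item $\pi$ is smooth over the complement $B^\circ$ of a hypersurface $\Delta$, and
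\item each component of each fibre has dimension $n$, meets $X_{\rm reg}$, and is Lagrangian there.
\end{itemize}
\end{definition}

If $X$ is smooth or projective, the last condition only needs to be checked on a general fibre (\cite{Mat00}, \cite[Theorem 18]{Sch}). The space $X$ has rational Gorenstein singularities, and $\omega_X$ is generated by $\sigma^n$. In particular $\pi$ is flat. We write $X^\circ=\pi^{-1}(B^\circ)$.

\subsection{Toric geometry of the covering space}

Fix data as in Main Construction \ref{con}, and put $H=\Hess\Phi$ and $Q_e=\rho_e\,u_e\otimes u_e$. By periodicity $Q_e$ maps $Y$ to $N$. We have
\begin{equation}\label{eq:q}
q^y=\exp\big(2\pi i(H+\alpha)y\big)\prod_e z_e^{Q_ey}.
\end{equation}
Choose a convex piecewise linear function $\psi_e$ of $\langle u_e,x\rangle$, with integer slopes and $\psi_e(0)=0$, whose slope jumps at each hyperplane of class $e$ by the multiplicity. Then
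\begin{equation}\label{eq:psi}
\psi_e(x+y)=\psi_e(x)+\psi_e(y)+Q_e(x,y)\qquad(x\in M_\R,\ y\in Y).
\end{equation}
The polyhedron $\{(x,h)\in M_\R\times\R^E: h_e\ge\psi_e(x)\text{ for all }e\}$ defines a toric variety, locally of finite type, with a map to $\C^E$. Let $\widetilde\Dol$ be its pullback along $(z_e)\colon B\to\C^E$. It is covered by charts $U_x$, for $x\in M_\R$, with coordinate algebras
\begin{equation}\label{eq:chart}
\bigoplus_{\chi\in M}\cO_B\cdot t^\chi\prod_ez_e^{\psi_{e,x}(\chi)}.
\end{equation}
Here $t\in T$, and $\psi_{e,x}(\chi)$ is the one-sided derivative of $\psi_e$ at $x$ in the direction $\chi$. If $x$ lies in an open chamber, then $U_x\simeq B\times T$. These charts meet every component of every fibre.

\begin{lemma}\label{lem:chart}
The space $\widetilde\Dol$ has symplectic singularities with respect to $\sigma=\frac1{2\pi i}\langle da\wedge d\log t\rangle$. It is flat over $B$, with semi-log-canonical central fibre. The chart $U_x$ is smooth if and only if the normals of the hyperplanes through $x$, listed with multiplicity, are part of a basis of $N$.
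\end{lemma}

\begin{proof}
The substitutions $t\mapsto z_e^{u_e}t$ preserve $\sigma$. Using them we may assume that $\psi_{e,x}(\chi)=m_e\max(0,\langle u_e,\chi\rangle)$, where $m_e\ge0$ is the multiplicity at $x$. Then \eqref{eq:chart} is the restriction to $B$ of the Coulomb branch of a torus with weights $u_e$ repeated $m_e$ times \cite[\S4]{BFN}, which is an affine hypertoric variety. It has symplectic singularities by \cite{Bel}, and the smoothness criterion is the usual one for hypertoric varieties \cite{BD}.

Flatness is visible in \eqref{eq:chart}. The central fibre is also the fibre $z=0$ of the normal toric variety with algebra $\bigoplus_\chi\C[z]\,t^\chi z^{\sum_e\psi_{e,x}(\chi)}$. There it is the reduced toric boundary, so it is semi-log-canonical \cite{Ale96}.
\end{proof}

\subsection{The quotient}

By \eqref{eq:psi}, the map $t\mapsto q^yt$ extends to an automorphism of $\widetilde\Dol$ carrying $U_x$ to $U_{x-y}$. It preserves $\sigma$, because $\Hess\mathcal F$ is a Hessian. The pairing $\exp 2\pi i(H+\alpha)(y,y')$ is symmetric on $Y$, so we can choose units $c^0_y\in\cO(B)^*$ with
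\begin{equation}\label{eq:c0}
c^0_{y+y'}=c^0_y\,c^0_{y'}\exp2\pi i(H+\alpha)(y,y').
\end{equation}
For a sufficiently divisible integer $k$ we put $c_y^k=(c_y^0)^k\prod_ez_e^{k\psi_e(y)}$.

\begin{proposition}\label{prop:quot}
For small $B$, the group $Y$ acts freely and properly discontinuously on $\widetilde\Dol$, and $\Dol(\cA,\Phi)=\widetilde\Dol/Y\to B$ is a Lagrangian fibration. For sufficiently divisible $k$ it carries a relatively ample line bundle whose sections are the series $\theta=\sum_\chi\theta_\chi(a)t^\chi$ with
\begin{equation}\label{eq:theta}
\theta_{\chi+ky}=c_y^k\,(q^y)^\chi\,\theta_\chi,\qquad \theta_\chi\in\cO(B)\cdot\prod_ez_e^{k\psi_e(\chi/k)}.
\end{equation}
\end{proposition}

\begin{proof}
There are finitely many cells $C$ of $\cA$ modulo $Y$. Choose $k$ so that the functions $k\psi_e(\cdot/k)$ are integral on $M$, and every $k\overline C$ is a normal lattice polyhedron with a lattice point in its relative interior. Put
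$$s_\chi=w_\chi\, t^\chi\prod_ez_e^{k\psi_e(\chi/k)}.$$
The units $w_\chi$ are set equal to $1$ on representatives of $M/kY$, and are then determined by
\begin{equation}\label{eq:perm}
s_{\chi+ky}(t)=c_y^k\,t^{ky}\,s_\chi(q^yt).
\end{equation}
This is consistent by \eqref{eq:psi} and \eqref{eq:c0}. The $s_\chi$ generate an invertible sheaf on $\widetilde\Dol$, on which $Y$ acts by \eqref{eq:perm}. The section $s_{\chi_0}$ is nonzero exactly on $U_x$, where $x=\chi_0/k$, and finitely many ratios $s_\chi/s_{\chi_0}$ generate the algebra of this chart.

We estimate these ratios. Put $v=\chi-\chi_0$. The ratio is the product of $w_\chi/w_{\chi_0}$, of the monomial of degree $v$ in \eqref{eq:chart}, and of $\prod_e z_e^{r_e}$. By convexity and \eqref{eq:psi},
$$0\le r_e=\tfrac1{2k}Q_e(v,v)+O(1+|v|),\qquad \log|w_\chi|=-\tfrac\pi k\Im H(\chi,\chi)+O(1+|\chi|).$$
On a compact subset of $U_x$ the monomial is at most $e^{O(1+|v|)}$. If all $|z_e|<\epsilon$ on $B$, it follows that
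$$\log|s_\chi/s_{\chi_0}|\le-\tfrac1k\Big(\pi\Im H+\tfrac12|\log\epsilon|\sum_eQ_e\Big)(v,v)+O(1+|v|).$$
For small $B$ and $\epsilon$, the form in brackets is uniformly positive definite. So the ratios have Gaussian decay.

The map $m=\sum_\chi\frac\chi k|s_\chi|^2/\sum_\chi|s_\chi|^2\colon\widetilde\Dol\to M_\R$ is therefore continuous, and it satisfies $m(q^yp)=m(p)-y$. Hence the action is free and properly discontinuous. At any point, $|s_\chi|$ attains its maximum at some $\chi_0$. After translating by $Y$, we may take $\chi_0$ in a fixed finite set. The locus where all $|s_\chi/s_{\chi_0}|\le1$ is proper over $B$, so the quotient is proper.

The hermitian metric $(\sum|s_\chi|^2)^{-1}$ is $Y$-invariant. It is relatively positive, since the ratios embed the charts over $B$. By Grauert's criterion the descended line bundle is relatively ample. The series \eqref{eq:theta} are the $\cO(B)$-combinations of the convergent sums $\sum_ys_{\chi+ky}$, so they are sections. Conversely, restricting a section to the chamber charts shows that it satisfies \eqref{eq:theta}. The remaining conditions of Definition \ref{def:lag} follow from Lemma \ref{lem:chart} and the description of the chamber charts.
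\end{proof}

This establishes Main Construction \ref{con}, and also the implication (b)$\Rightarrow$(c) of Theorem \ref{main}.

\section{Volume growth}

Let $\pi\colon X\to B$ be a Lagrangian fibration over a small ball around $0$. We shrink $B$ freely, and assume that all components $D=\{f_D=0\}$ of $\Delta$ pass through $0$. Fix a relatively very ample line bundle $L$, and a K\"ahler form $\omega\in c_1(L)$ restricted from $B\times\P^r$.

\subsection{Preliminaries on periods}

For $b\in B^\circ$ and $v\in T_bB$, contracting $\sigma$ with a lift of $v$ gives a holomorphic $1$-form $\sigma_v$ on $X_b$. A cycle $\nu\in\Lambda=H_1(X_b,\Z)$ defines a multivalued closed $1$-form $\lambda_\nu(v)=\int_\nu\sigma_v$ on $B^\circ$.

Functions on $B$ have commuting Hamiltonian vector fields. These extend to $X$ by normality, and are complete because they are tangent to the fibres. So $T_b^*B$ acts on $X_b$ for every $b\in B$. We denote by $\xi_\lambda$ the vector field of $\lambda\in T_b^*B$, with the sign convention $\sigma_v(\xi_\lambda)=\lambda(v)$. On a smooth fibre the action is transitive, with stabiliser $\{\lambda_\nu:\nu\in\Lambda\}$.

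Let $N\subset\Lambda$ be a primitive sublattice which is Lagrangian for $c_1(L)$. Put $M=N^\vee$ and $T=N\otimes\C^*$. The polarisation embeds $Y=\Lambda/N$ in $M$ with finite index. By Riemann's relations, $X_b\simeq T/q^Y$ with $q^y=\exp2\pi i(\tau+\alpha)y$. Here $\tau$ is symmetric with $\Im\tau>0$, and $\alpha$ is a constant alternating form with $2\alpha(Y,Y)\subset\Z$. The form $\alpha$ measures the failure of a chosen complement of $N$ to be isotropic.

A basis of $N$ gives a local frame $\lambda_1,\dots,\lambda_n$ of $T^*B^\circ$. For the \emph{Hodge norm} $\|v\|^2=i\int_{X_b}\sigma_v\wedge\bar\sigma_v\wedge\omega^{n-1}$, the Gram matrix of the dual frame is a constant multiple of $\Im\tau$. Moreover
\begin{equation}\label{eq:V}
V={\rm const}\cdot\det\Im\tau\cdot|\lambda_1\wedge\dots\wedge\lambda_n/db_1\cdots db_n|^2.
\end{equation}

\begin{lemma}\label{lem:hodge}
Near $0$ the Hodge metric has integrable coefficients, and $\|v\|\ge c|v|$ for some $c>0$. Furthermore $V$ is bounded below by a positive constant, and $-\log V$ extends to a plurisubharmonic function on $B$.
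\end{lemma}

\begin{proof}
The $(1,1)$-form of the Hodge metric is a multiple of the fibre integral of $\sigma\wedge\bar\sigma\wedge\omega^{n-1}$. It has locally finite mass, since $\sigma$ extends to a resolution of $X$.

For $|\lambda|\le1$ the fields $\xi_\lambda$ are uniformly bounded with respect to $\omega$. So $\sigma_v(\xi_\lambda)=\lambda(v)$ gives $|\sigma_v|\ge c'|v|$ at every point of $X_b$. The $\omega$-volume of $X_b$ is constant, and the lower bound for $\|v\|$ follows. It implies the one for $V$, which is a multiple of the determinant of the Hodge metric. Finally, $-\log\det\Im\tau$ is plurisubharmonic on Siegel space. So $-\log V$ is plurisubharmonic on $B^\circ$, and it extends because it is bounded above.
\end{proof}

\subsection{Unipotent monodromy}

The next lemma holds for any polarised family of abelian varieties over the complement of a hypersurface germ.

\begin{lemma}\label{lem:unip}
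If the monodromy group is unipotent, then $N$ can be chosen to consist of invariant cycles. For this choice
$$\tau=H+\frac1{2\pi i}\sum_DQ_D\log f_D,$$
where $H$ is holomorphic on $B$, the maps $Q_D\colon Y\to N$ are symmetric and positive semidefinite, and $\Im H(0)$ is positive definite on $\bigcap\ker Q_D$. In particular, near $0$ we have $c\le\Im\tau\le C(1+\sum_D|\log|f_D||)$.
\end{lemma}

\begin{proof}
The monodromy group is generated by meridians. By the positivity of the monodromy pairing \cite{Schm}, a unipotent meridian acts on $\Lambda_\R$ as $x\mapsto x+\sum_i(x,\delta_i)\delta_i$, for mutually orthogonal real vectors $\delta_i$. Here $(\ ,\ )$ is the polarisation, with a sign that is the same for all meridians. The product of two meridians has trace $2n-\sum_{i,j}(\delta_i,\delta'_j)^2$, and this must be $2n$. So the vectors $\delta_i$ of all meridians together span a rational isotropic subspace. Any primitive Lagrangian $N$ whose span contains this subspace consists of invariant cycles.

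The monodromy is then trivial on $Y$ too, so $q^y\colon B^\circ\to T$ is single-valued. For $y\ne0$, the function $(q^y)^y$ has modulus $\exp(-2\pi\Im\tau(y,y))<1$. It therefore extends holomorphically to $B$, with zeros only on $\Delta$. By polarisation, $q^y$ is a product of powers of the $f_D$ and a holomorphic map $B\to T$. This gives the formula, with $Q_D\ge0$. For nonzero real $x\in\bigcap\ker Q_D$, the pluriharmonic function $\Im H(x,x)$ is positive on $B^\circ$, hence on $B$. The bounds follow.
\end{proof}

\subsection{The defect of an arc}

An \emph{arc} is a germ $\gamma\colon(\C,0)\to(B,0)$ not contained in $\Delta$. For suitable $m$, the arc $\gamma_m(s)=\gamma(s^m)$ has unipotent monodromy. Choose $N$ along $\gamma_m$ as in Lemma \ref{lem:unip}. The frame dual to $\lambda_1,\dots,\lambda_n$ has logarithmically bounded Hodge norm. By Lemma \ref{lem:hodge} it extends holomorphically, and spans a subsheaf
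$$\cE_\gamma\subset\gamma_m^*T_B.$$
This is the Hodge bundle of Deligne's canonical extension. We define the \emph{defect} $\df(\gamma)$ as its colength divided by $m$. By \eqref{eq:V}, for some $r\ge0$,
\begin{equation}\label{eq:growth}
V(\gamma(s))\asymp|s|^{-2\df(\gamma)}\,|\log|s||^r.
\end{equation}
So condition (d) says that some arc has defect zero.

\begin{lemma}\label{lem:sixth}
A nonzero defect is at least $1/6$.
\end{lemma}

\begin{proof}
The inclusion $\cE_\gamma\subset\gamma_m^*T_B$ is $\mu_m$-equivariant. Choose a basis of $\cE_\gamma$ whose $j$-th element has the character of $s^{k_j}$, where $0\le k_j<m$. This element is $s^{k_j}$ times an invariant section of $\gamma_m^*T_B$. Thus $\df(\gamma)-\sum k_j/m$ is a nonnegative integer, and we are done if all $k_j$ vanish.

The numbers $\exp(\pm2\pi ik_j/m)$ are the eigenvalues of the monodromy along $\gamma$, so they form a Galois stable set. Every root of unity other than $1$ has a conjugate $e^{2\pi i\beta}$ with $1/6\le\beta\le1/2$. Hence, if some $k_j$ is nonzero, one of the numbers $k_j/m$ equals such a $\beta$ or $1-\beta$.
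\end{proof}

\subsection{Logarithmic growth forces unipotence}

\begin{lemma}\label{lem:smooth}
If (d) holds, then $\pi$ is smooth at a general point of every component of $X_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:growth}, the restriction of $-\log V$ to some arc has Lelong number zero. So $-\log V$ has Lelong number zero at $0$. By Skoda's theorem \cite{Sko}, every positive power of $V$ is integrable near $0$. H\"older's inequality shows that $|b|^{-(2n-1)}V$ is integrable near $0$. Equivalently, $|\pi|^{-(2n-1)}|\sigma^n|^2$ is integrable near $X_0$.

A general point of a component of $X_0$ lies in $X_{\rm reg}$, where $\sigma^n$ has no zeros. Suppose that $d\pi$ has rank less than $n$ along this component. On each transversal slice there are then coordinates $w$ with $|\pi|^2\le C(|w_1|^2+\dots+|w_{n-1}|^2+|w_n|^4)$. The power $-(n-\frac12)$ of the right-hand side is not integrable, which contradicts Fubini's theorem.
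\end{proof}

\begin{proposition}\label{prop:cda}
In Theorem \ref{main}, (c) implies (d), and (d) implies (a).
\end{proposition}

\begin{proof}
Assume (c). Let $X'$ be the preimage of a line through $0$ which is not contained in $\Delta$, with coordinate $s$. It is Gorenstein, and smooth away from the reduced Cartier divisor $X_0$, so it is normal. By inversion of adjunction (\cite{Kaw}, and \cite{Fuj} for analytic spaces), $(X',X_0)$ is log canonical. Hence $(X',(1-\epsilon)X_0)$ is klt for $0<\epsilon<1$. Integrating over the fibres, $|s|^{2\epsilon-2}V$ is integrable on the line for all such $\epsilon$. By \eqref{eq:growth} the defect of the line is zero.

Assume (d). By Lemma \ref{lem:smooth} there is a section $\mathsf s$ through the smooth locus of $\pi$. Acting on $\mathsf s$ defines a local biholomorphism $T^*B\to X$. The preimage $\mathbb L$ of $\mathsf s(B)$ is closed in $T^*B$ and \'etale over $B$. Over $B^\circ$ it is the period lattice.

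Along an arc of defect zero, the covectors $\lambda_1,\dots,\lambda_n$ have limits in $T_0^*B$. The limits lie in $\mathbb L$, so they belong to sections of $\mathbb L$ defined on a neighbourhood of $0$ in $B$. These sections agree with the $\lambda_j$ along the arc. So the local monodromy group acts trivially on a Lagrangian sublattice $N$, hence also on $\Lambda/N$. It is therefore unipotent.
\end{proof}

\section{Uniformisation}

We now assume (a) and prove (b). Choose $N$ as in Lemma \ref{lem:unip}.

\subsection{The prepotential}

\begin{proposition}\label{prop:prep}
There are coordinates $a\colon(B,0)\to(M_\C,0)$ with $\lambda_\nu=d\langle\nu,a\rangle$ for $\nu\in N$. The components $D$ with $Q_D\ne0$ are hyperplanes $z_e=\langle u_e,a\rangle=0$, with $u_e\in N$ primitive, and $Q_D=\rho_e\,u_e\otimes u_e$. Taking $f_D=z_e$ for these components, we have $H=\Hess\Phi$ for a holomorphic function $\Phi$.
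\end{proposition}

\begin{proof}
Since $\Im\tau\ge c$, the form $\sum|\lambda_j|^2$ is bounded by a multiple of the Hodge metric. By Lemma \ref{lem:hodge} the $\lambda_j$ are square integrable, so they extend to closed holomorphic forms on $B$. This defines $a$. The volume $V$ is bounded below and $\det\Im\tau$ grows logarithmically. By \eqref{eq:V}, the Jacobian of $a$ cannot vanish along a hypersurface. So it has no zeros.

The remaining periods $\langle(\tau+\alpha)y,da\rangle$ are closed as well. Hence $\partial\tau_{ij}/\partial a_l$ is symmetric in all three indices. Taking the residue along $D$, we find that $Q_D\otimes df_D$ is a symmetric $3$-tensor at the smooth points of $D$. If $Q_D\neq0$, this forces $Q_D=\rho\,u\otimes u$ with $u\in N$ primitive, and $df_D$ proportional to $d\langle u,a\rangle$ along $D$. So $\langle u,a\rangle$ is constant on $D$, and the constant is zero since $0\in D$.

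The logarithmic part of $\tau$ is now the Hessian of $\mathcal F-\Phi$ in Main Construction \ref{con}. Therefore $dH$ is totally symmetric, and $H$ is a Hessian.
\end{proof}

It follows that $V$ has logarithmic growth on all of $B$. So Lemma \ref{lem:smooth} applies to every fibre.

The Hamiltonian flows of the functions $\langle\nu,a\rangle$, for $\nu\in N$, have period $1$ on $X^\circ$ and hence on $X$. They define an action of $T$ on $X$. Let $\mathsf s$ be a section through the smooth locus of $\pi$, over a ball $U\subset B$. We obtain a local biholomorphism
$$\varpi_{\mathsf s}\colon U\times T\to X,\qquad (b,t)\mapsto t\cdot\mathsf s(b).$$
Over $U\cap B^\circ$ it is the quotient map by $q^Y$.

\subsection{Theta frames}

On a smooth fibre $T/q^Y$, a \emph{theta frame} is a trivialisation $\fr$ of the pullback of $L$ to $T$ such that
$$\fr(q^yt)=c_y\,t^y\,\fr(t)\qquad(y\in Y)$$
for some constants $c_y$. By the Appell--Humbert theorem, theta frames exist and are unique up to factors $ct^\chi$ with $\chi\in M$. Locally on $B^\circ$ they can be chosen holomorphically. A translate of a theta frame is a theta frame.

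\begin{lemma}\label{lem:frame}
The bundle $\varpi_{\mathsf s}^*L$ has a trivialisation on $U\times T$ which is a theta frame over every point of $U\cap B^\circ$.
\end{lemma}

\begin{proof}
Let $\square=\sum\xi_j^2$, where the vector fields $\xi_j$ generate the action of $T$ and correspond to a basis of $N$. Choose local generators $\fr_i$ of $L$ on an open cover $(X_i)$ of $X$. On $X_i\cap X^\circ$ put $h_i=\square\log(\fr_i/\fr)$, where $\fr$ is any local choice of theta frame. This is well defined, because $\square$ kills $\log(c(b)t^\chi)$.

The cocycle $h_i-h_j=\square\log(\fr_i/\fr_j)$ is holomorphic over all of $B$. Its class in $H^1(X,\cO_X)=H^0(B,R^1\pi_*\cO_X)$ vanishes over $B^\circ$. But $R^1\pi_*\cO_X=R^1\pi_*\omega_X$ is torsion free, by Koll\'ar's theorem in the analytic form \cite{Tak}, applied to a resolution of $X$. So, after refining the cover, $h_i-h_j=h_i'-h_j'$ with $h_i'\in\cO(X_i)$. The differences $h_i-h_i'$ glue to a holomorphic function on $X^\circ$, which comes from $B^\circ$.

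The space $U\times T$ is Stein, and $c_1(\varpi_{\mathsf s}^*L)=0$ since $N$ is isotropic. Choose any trivialisation $\fr'$. Locally on $U\cap B^\circ$ write $\fr'/\fr=c(b)\,t^\chi e^g$, where the Laurent series of $g$ in $t$ has no constant term. The function $g$ does not depend on $\fr$, so it is holomorphic on $(U\cap B^\circ)\times T$. We have
$$\square g=\big(\square\log(\fr'/\fr_i)+h_i'\big)+(h_i-h_i').$$
The first term is holomorphic on $U\times T$, and the second depends only on $b$. The operator $\square$ multiplies $t^\chi$ by $-4\pi^2|\chi|^2$. Inverting it on the nonconstant terms, we see that $g$ extends holomorphically to $U\times T$. Then $e^{-g}\fr'$ is the required trivialisation.
\end{proof}

\subsection{Recovering the arrangement}\label{sub:arr}

Fix a section $\mathsf s$ over $B$ through the smooth locus, and a trivialisation $\fr$ as in Lemma \ref{lem:frame}. Its multipliers $c_y\in\cO(B^\circ)^*$ satisfy $c_{y+y'}=c_yc_{y'}(q^y)^{y'}$. The sections of $L^k$ on $X^\circ$ are the series $\theta=\sum\theta_\chi t^\chi$, with $\theta_\chi\in\cO(B^\circ)$, such that
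\begin{equation}\label{eq:fe}
\theta_{\chi+ky}=c_y^k(q^y)^\chi\theta_\chi.
\end{equation}
If $\theta$ extends to $X$, then the $\theta_\chi$ are holomorphic on $B$. For every $\chi$ there is a section of $L$ on $X$ with $\theta_\chi\ne0$, because this holds on a smooth fibre and $B$ is Stein. So \eqref{eq:fe} shows that the $c_y$ are meromorphic on $B$.

\begin{lemma}\label{lem:convex}
For each component $D$ of $\Delta$ there is a convex function $\psi_D\colon M_\R\to\R$ with the following properties.
\begin{enumerate}
\item[(i)] A series satisfying \eqref{eq:fe} extends to $X$ if and only if $\ord_D\theta_\chi\ge k\psi_D(\chi/k)$ for all $D$ and $\chi$.
\item[(ii)] We have $\psi_D(x+y)=\psi_D(x)+Q_D(x,y)+\ord_Dc_y$ for $y\in Y$.
\item[(iii)] If $Q_D=0$, then $\psi_D$ is a constant integer. If $D=\{z_e=0\}$, then $\psi_D$ is a piecewise linear function of $\langle u_e,x\rangle$, and its affine pieces have integer coefficients.
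\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a small ball around a general point $b_D$ of $D$. For each component of $X_{b_D}$ choose a section $\mathsf s'$ over $U$ through a general point of it, and a trivialisation $\fr'$ as in Lemma \ref{lem:frame}. Include $(\mathsf s,\fr)$ among these choices. Since $\pi$ is equidimensional, every component of $\pi^{-1}(D)$ meets the image of one of the maps $\varpi_{\mathsf s'}$.

Locally on $U\setminus D$ we can write $\mathsf s'=t'(b)\cdot\mathsf s$, where $t'$ is determined up to $q^Y$. By the uniqueness of theta frames,
$$\fr(b,t't)=c(b)\,t^{\chi_0}\,\fr'(b,t).$$
Replacing $t'$ by $q^yt'$ replaces $\chi_0$ by $\chi_0+y$. But $\chi_0$ is constant under analytic continuation. So $t'$ and $c$ are single-valued on $U\setminus D$.

In the frame $t^{\chi_0}\fr'$, the Laurent coefficients of a section $\theta$ of $L^k$ are $\theta_\chi\,t'^\chi c^k$. Applying this to global sections of $L$ with $\theta_\chi\neq0$, we see that $t'$ and $c$ are meromorphic. Consider the integral affine function
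$$l(x)=-\langle\ord_Dt',x\rangle-\ord_Dc.$$
The section $\theta$ extends over the chart $\varpi_{\mathsf s'}$ if and only if $\ord_D\theta_\chi\ge k\,l(\chi/k)$ for all $\chi$.

Let $\psi_D$ be the supremum of these functions $l$, over all chosen $\mathsf s'$ and all determinations of $t'$. It is finite on $M$, being bounded by $\ord_D\theta_\chi$ for sections of $L$. By convexity it is finite everywhere. Assertion (i) follows from the normality of $X$.

Replacing $t'$ by $q^yt'$ replaces $c$ by $c\,c_yt'^y$. It therefore replaces $l(x)$ by $l(x+y)-Q_D(x,y)-\ord_Dc_y$. This proves (ii).

The pair $(\mathsf s,\fr)$ contributes $l=0$, so $\psi_D\ge0$. Applying (ii) to $\pm y\in Y\cap\ker Q_D$ shows that $\ord_Dc_y=0$ for such $y$. So each $l$ is bounded above on $Y\cap\ker Q_D$, and its linear part vanishes on $\ker Q_D$. The linear part therefore lies in $\Z u_e$, or is zero if $Q_D=0$. This proves (iii).
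\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem:chart} and Proposition \ref{prop:cda}, only (a)$\Rightarrow$(b) remains. Dividing the sections of $L^k$ by $\prod_D f_D^{k\psi_D(0)}$, we may assume that $\psi_D(0)=0$ for all $D$. Then $\ord_Dc_y=\psi_D(y)$, and $\psi_D=0$ whenever $Q_D=0$. For $D=\{z_e=0\}$ write $\psi_e=\psi_D$.

Let $\cA$ consist of the hyperplanes along which the $\psi_e$ bend, with the jumps of slope as multiplicities. By Lemma \ref{lem:convex} it is rational and $Y$-periodic, with densities $\rho_e$. The function $\Phi$ of Proposition \ref{prop:prep} satisfies the required positivity by Lemma \ref{lem:unip}. The units $c^0_y=c_y/\prod z_e^{\psi_e(y)}$ satisfy \eqref{eq:c0}.

Both $X$ and $\Dol(\cA,\Phi)$ contain $(B^\circ\times T)/Y$ as a dense open subset. By Lemma \ref{lem:convex} and Proposition \ref{prop:quot}, both carry relatively ample bundles whose sections are the series \eqref{eq:theta}, for all sufficiently divisible $k$. Thus they are the closure of the image of the same map $(B^\circ\times T)/Y\to B\times\P^r$. We obtain a $T$-equivariant isomorphism over $B$.

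The two symplectic forms are $T$-invariant and have the same moment map $a$. So they differ by the pullback of the closed holomorphic form $\mathsf s^*\sigma$. Write a primitive of this form as $\langle\beta(a),da\rangle$, with $\beta\colon B\to N_\C$. Composing with the action of $\exp(\pm2\pi i\beta)$ removes the difference.
\end{proof}

\subsection{The Kirchhoff polynomial of a semistable point}

Let $N'$ be the saturation of the span of the $u_e$, and let $\iota$ be the index of the image of $Y$ in the dual of $N'$. Define
$$\Psi(x)=\iota\sum_I\det(u_I)^2\prod_{e\in I}\rho_ex_e,$$
where $I\subset E$ runs over the sets for which $u_I=(u_e)_{e\in I}$ is a basis of $N'_\Q$, and determinants are taken in $N'$. We call $(u_e)$ \emph{unimodular} if all these determinants are $\pm1$. We call $\cA$ \emph{simple} if the normals of the hyperplanes through any point, listed with multiplicity, are linearly independent.

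\begin{corollary}\label{cor:kir}
Let $0$ be a semistable point.
\begin{enumerate}
\item[(i)] The space $X$ is smooth near $X_0$ if and only if $\cA$ is simple and $(u_e)$ is unimodular. In this case $X_0$ is locally a product of nodes and a smooth factor, and it has $\Psi(1,\dots,1)$ irreducible components.
\item[(ii)] Near $0$, the family $X^\circ$ extends to a Lagrangian fibration with smooth total space if and only if $(u_e)$ is unimodular.
\item[(iii)] Along an arc on which $z_e$ vanishes to order $x_e$, the component group of the N\'eron model has order $\Psi(x)$.
\item[(iv)] As $a\to0$, the ratio $V(a)/\Psi\big((-\log|z_e|)_e\big)$ tends to a positive constant.
\end{enumerate}
\end{corollary}

\begin{proof}
Hyperplanes with independent normals always meet. So the criterion in (i) follows from Lemma \ref{lem:chart}, and the smooth charts are open in products of copies of $\C^2$ and $T^*\C^*$. The components of $X_0$ correspond to the chambers modulo $Y$. In $M_\R/\bigcap u_e^\perp$, sending a chamber to its lowest vertex for a generic linear form is a bijection between chambers and vertices. Each $I$ contributes $\iota\prod_{e\in I}\rho_e$ vertices modulo $Y$.

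The $u_e$ are determined by the monodromy, so unimodularity is necessary in (ii). Conversely, split the multiple hyperplanes and move the finitely many $Y$-orbits by generic small rational amounts. This gives a simple arrangement with the same densities, hence with the same $X^\circ$.

The group in (iii) is the torsion of the cokernel of the monodromy minus the identity on $\Lambda$. This is the cokernel of $\sum x_eQ_e\colon Y\to N'$, which has order $\Psi(x)$ by the Cauchy--Binet formula. The same formula and \eqref{eq:V} give (iv).
\end{proof}

\begin{example}
Consider the $\mathrm{GL}_r$ Hitchin system of coprime degree near a nodal spectral curve with dual graph $\Gamma$. The vanishing cycles are disjoint, so the point is semistable. The $u_e$ are the classes in $H^1(\Gamma,\Z)$ of the edges which are not bridges, and each of these nodes is smoothed to first order along the Hitchin base. After rescaling, $\cA$ consists of hyperplanes $\langle[e],x\rangle\in\eta_e+\Z$. So the Hitchin system is locally \emph{isomorphic} to a system with the charts of \cite{GM}, once the prepotential is included. The prepotential also accounts for the Jacobian of the normalised curve.
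\end{example}

\begin{example}
Graphs do not suffice. Take a smooth cubic fourfold which has the Segre cubic as a hyperplane section, and Sacc\`a's hyperk\"ahler compactification of its intermediate Jacobian fibration \cite{Sac}. The ten vanishing cycles span a Lagrangian and realise the regular matroid $R_{10}$ \cite{Gwe}, which has $162$ bases. The fibre over the Segre cubic therefore has $162$ irreducible components, and their normalisations are smooth toric fivefolds.
\end{example}

\section{Counting along the base}

Let $\pi\colon X\to\P^n$ be a Lagrangian fibration with $n\geq2$, and put $\cT=T_{\P^n}$. The local monodromy group is constant along the strata of a Whitney stratification of $\Delta$, and unipotence is an open condition. So $Z$ is a closed algebraic subset.

\subsection{Preliminaries on the Hodge bundle}

Let $W\subset\P^n$ be a linear subspace not contained in $\Delta$. A \emph{unipotent cover} is a generically finite surjection $p\colon W'\to W$ from a smooth projective variety, such that $p^{-1}(\Delta)$ lies in a simple normal crossing divisor with unipotent local monodromies. Such covers exist, by passing to a level structure and resolving. We write $d=\deg p$ and $h=p^*c_1(\cO(1))$.

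The canonical extension of first de Rham cohomology fits into an exact sequence of vector bundles
$$0\to\cE'\to\cH'\to\cE'^\vee\to0,$$
which is compatible with further pullback \cite{Schm}. The bundle $\cE'$ is nef on curves that are not contained in the boundary, by the semipositivity theorem of Griffiths and Fujita. The rational Chern classes of $\cH'$ vanish \cite[Appendix B]{EV}, so
\begin{equation}\label{eq:ch2}
\ch_2(\cE')=0.
\end{equation}
Restricting to arcs, we see that $v\mapsto\sigma_v$ identifies $\cE'$ with a subsheaf of $p^*\cT$. The two sheaves agree at a point $w\in W'$ if and only if $p(w)$ is semistable. Indeed, at a semistable point every arc has defect zero by Proposition \ref{prop:prep}. The converse is the implication (d)$\Rightarrow$(a).

We will use Bogomolov's inequality in the following form \cite[Theorem 7.3.3]{HL}. On a smooth projective surface, a torsion free sheaf $G$ of rank $r$ which is slope semistable for a nef and big class satisfies
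\begin{equation}\label{eq:bog}
2\ch_2(G)\le c_1(G)^2/r.
\end{equation}

\subsection{Local Chern numbers}

Let $S\not\subset\Delta$ be a plane, $p\colon S'\to S$ a unipotent cover, and $x$ an isolated point of $Z\cap S$. Put $P=p^{-1}(x)$.

A \emph{pair} $\mathbf G=(G,G')$ consists of a vector bundle $G$ on a Zariski neighbourhood $U$ of $x$, a vector bundle $G'$ on $p^{-1}(U)$, and an isomorphism $p^*G\simeq G'$ away from $P$. It defines a class $[p^*G]-[G']$ in the Grothendieck group of coherent sheaves supported on $P$. We put
$$\delta(\mathbf G)=\frac1d\int_{S'}\ch_2\big([p^*G]-[G']\big).$$
Concretely, trivialise $G$ near $x$, and glue $G'$ to the trivial bundle on $S'\setminus P$. If $F$ is the resulting bundle on $S'$, then $\delta(\mathbf G)=-\ch_2(F)/d$. In particular $\delta(\mathbf G^\vee)=\delta(\mathbf G)$.

\begin{definition}\label{def:kappa}
Let $\mathbf E=(\cT|_S,\cE')$. The \emph{local Chern number} at $x$ is $\kappa_x=48\,\delta(\mathbf E)$.
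\end{definition}

This does not depend on the cover, since any two covers are dominated by a third.

\begin{lemma}\label{lem:pos}
We have $\kappa_x>0$.
\end{lemma}

\begin{proof}
Let $F$ be the bundle attached to $\mathbf E$. It is trivial on the preimage of a general line, hence $h$-semistable. We have $c_1(F)=-D$, where $D$ is the zero divisor of $\det\cE'\to p^*\det\cT$ near $P$. The divisor $D$ is effective and contracted by $p$. It is nonzero because $x$ is not semistable. The Hodge index theorem gives $D^2<0$, and \eqref{eq:bog} gives $\ch_2(F)<0$.
\end{proof}

\subsection{Integrality by reduction modulo primes}

The invariant $\delta$ makes sense over any algebraically closed field.

\begin{lemma}\label{lem:add}
Let $0\to\mathbf G_1\to\mathbf G_2\to\mathbf G_3\to0$ be a complex of pairs which is exact on $p^{-1}(U)$ and on $U\setminus\{x\}$. Then $\delta(\mathbf G_2)\equiv\delta(\mathbf G_1)+\delta(\mathbf G_3)$ modulo $\Z$.
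\end{lemma}

\begin{proof}
Since $G'_\bullet$ is exact, the alternating sum of the classes $[p^*G_i]-[G_i']$ is the class of the complex $p^*G_\bullet$. The complex $G_\bullet$ has homology supported at $x$, so its class is an integer multiple of $[\cO_x]$. The derived pullback of $\cO_x$ has $\ch_2$ equal to $d$.
\end{proof}

\begin{proposition}\label{prop:int}
The number $\kappa_x$ is an integer.
\end{proposition}

\begin{proof}
Shrink $U$ so that $U\cap Z=\{x\}$ and the reduced curve $\Delta\cap U$ is smooth away from $x$. On $U\setminus\{x\}$ the de Rham bundle has a canonical extension, with Hodge bundle $\cT|_U$. Its reflexive hull $\cH$ on the smooth surface $U$ is locally free. This gives a pair $\mathbf H=(\cH,\cH')$. The maps of the Hodge sequence extend over $x$, and Lemma \ref{lem:add} yields
\begin{equation}\label{eq:one}
\delta(\mathbf H)\equiv2\,\delta(\mathbf E)\pmod\Z.
\end{equation}

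Spread out all the data over a finitely generated subring of $\C$. For every sufficiently large prime $\ell$, we can specialise to a general geometric point of characteristic $\ell$. This preserves the Chern numbers, hence $\delta$ and \eqref{eq:ch2}. Let $\Fr$ denote absolute Frobenius. Where the family is smooth, the conjugate filtration is an exact sequence
\begin{equation}\label{eq:conj}
0\to\Fr^*\cE'^\vee\to\cH'\to\Fr^*\cE'\to0.
\end{equation}

This sequence extends, as an exact sequence, over the generic points of the boundary divisors. Indeed, the claim can be checked after a finite cover. So we may assume that, before specialising, the family had a semistable model at these points. Its logarithmic de Rham cohomology is the canonical extension. For large $\ell$, its logarithmic Hodge sheaves remain locally free and its Hodge spectral sequence degenerates. The logarithmic Cartier isomorphism then gives the exact sequence \eqref{eq:conj}; see \cite{Ill}.

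By normality the maps in \eqref{eq:conj} extend to all of $S'$, and the resulting complex is exact outside a finite set. It is exact on the left and in the middle, because the kernel of $\cH'\to\Fr^*\cE'$ is reflexive. The cokernel on the right has length
$$\ch_2(\Fr^*\cE'^\vee)+\ch_2(\Fr^*\cE')-\ch_2(\cH')=2(\ell^2-1)\ch_2(\cE')=0.$$
So \eqref{eq:conj} is exact on $S'$.

In the same way we obtain a complex $\Fr^*\cT^\vee\to\cH\to\Fr^*\cT$ on $U$ which is exact outside a finite set. Shrinking $U$, we may assume that it is exact away from $x$. The two complexes are compatible under $p^*$, since they are so on a dense open set. Frobenius multiplies $\ch_2$ by $\ell^2$. Lemma \ref{lem:add} now gives
$$\delta(\mathbf H)\equiv2\ell^2\,\delta(\mathbf E)\pmod\Z.$$

Comparing with \eqref{eq:one}, we find that $(\ell^2-1)\cdot2\delta(\mathbf E)$ is an integer for all large primes $\ell$. By Dirichlet's theorem, every unit modulo the denominator of $2\delta(\mathbf E)$ has square $1$. So this denominator divides $24$, and $\kappa_x=24\cdot2\delta(\mathbf E)$ is an integer.
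\end{proof}

\subsection{The global formula}

\begin{proof}[Proof of Theorem \ref{global}]
(i) Suppose that $Z$ has a component of codimension $c\ge3$. Let $x$ be a general point of it, and $W$ a general $c$-dimensional linear subspace through $x$. Then $x$ is isolated in $Z\cap W$. Choose a unipotent cover $p\colon W'\to W$ on which the ideal of $x$ becomes an invertible ideal $\cO(-D_0)$. Glue $\cE'$ near $p^{-1}(x)$ to the trivial bundle elsewhere, obtaining a bundle $F$.

The bundle $F$ is trivial on the preimage of a general hyperplane. On $D_0$ it agrees with $\cE'$, for which \eqref{eq:ch2} holds. Since $c\geq3$, every term in the expansion of $(h-D_0)^{c-2}$ contains a factor $h$ or $D_0$. Hence
$$\ch_2(F)\cdot(h-D_0)^{c-2}=0.$$
The hyperplanes through $x$ define a base point free linear system in the class $h-D_0$. By Bertini's theorem, the intersection of $c-2$ general members is a disjoint union of unipotent covers of a plane through $x$. On each of them $\ch_2(F)<0$, by Lemma \ref{lem:pos}. This is a contradiction.

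(ii) Let $S$ be a general plane. The set $\Sigma$ of isolated points of $Z\cap S$ has $\deg Z_2$ elements. Let $p\colon S'\to S$ be a unipotent cover. Let $G\subset p^*\cT$ be the vector bundle which equals $p^*\cT$ near $p^{-1}(\Sigma)$, and equals $\cE'$ elsewhere. By \eqref{eq:ch2},
\begin{equation}\label{eq:sum}
\frac{2\ch_2(G)}d=\frac1{24}\sum_{x\in\Sigma}\kappa_x.
\end{equation}
A general line in $S$ meets $Z$ in $\deg Z_1$ points. At each of them its defect is nonzero, hence at least $1/6$ by Lemma \ref{lem:sixth}. Therefore
\begin{equation}\label{eq:c1}
\frac{c_1(G)\cdot h}d\le n+1-\frac{\deg Z_1}6.
\end{equation}

Let $K\subset p^*\cO(1)^{\oplus(n+1)}$ be the preimage of $G$ under the surjection in the Euler sequence. It is an extension of $G$ by $\cO$, so it has the same $c_1$ and $\ch_2$ as $G$. Let $K_j$ be its Harder--Narasimhan factors with respect to $h$, with ranks $r_j$ and slopes $\mu_j=c_1(K_j)\cdot h/(r_jd)$.

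We have $\mu_j\le1$, because $K$ is a subsheaf of $p^*\cO(1)^{\oplus(n+1)}$. We have $\mu_j\ge0$, because on the preimage of a general line $K$ is an extension of the nef bundle $\cE'$ by $\cO$. By \eqref{eq:bog} and the Hodge index theorem,
$$\frac{2\ch_2(K)}d\le\sum_j\frac{c_1(K_j)^2}{r_jd}\le\sum_jr_j\mu_j^2\le\sum_jr_j\mu_j=\frac{c_1(K)\cdot h}d.$$
Together with \eqref{eq:sum} and \eqref{eq:c1}, this gives
$$4\deg Z_1+\sum_{x\in\Sigma}\kappa_x\le24(n+1).$$
Each $\kappa_x$ is at least $1$, by Lemma \ref{lem:pos} and Proposition \ref{prop:int}.

(iii) If $Z_1=\emptyset$, then $G=p^*\cT$. The Euler sequence gives $2\ch_2(G)/d=n+1$, and \eqref{eq:sum} is the asserted identity.
\end{proof}

\begin{example}\label{ex:72}
Consider the K3 double cover of $\P^2$ branched along a general sextic, and the relative compactified Jacobian of the preimages of lines. This is a Lagrangian fibration over the dual plane. Simple tangents and bitangents give nodal curves, which are semistable points. The $72$ flex lines give cuspidal curves, which are not. So $\deg Z_2=72=24(2+1)$, the bound is attained, and every $\kappa_x$ equals $1$.
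\end{example}

It would be interesting to describe the germs with small $\kappa_x$, and to determine which regular matroids occur at semistable points of compact hyperk\"ahler manifolds.

\begin{thebibliography}{Mat00}\small
\bibitem[Ale96]{Ale96} V. Alexeev, \emph{Log canonical singularities and complete moduli of stable pairs}, arXiv:alg-geom/9608013.
\bibitem[Ale02]{Ale02} V. Alexeev, \emph{Complete moduli in the presence of semiabelian group action}, Ann. of Math. 155 (2002).
\bibitem[Bel]{Bel} G. Bellamy, \emph{Coulomb branches have symplectic singularities}, Lett. Math. Phys. 113 (2023).
\bibitem[BD]{BD} R. Bielawski, A. Dancer, \emph{The geometry and topology of toric hyperk\"ahler manifolds}, Comm. Anal. Geom. 8 (2000).
\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
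\bibitem[DMS]{DMS} Z. Dancso, M. McBreen, V. Shende, \emph{Deletion-contraction triangles for Hausel--Proudfoot varieties}, arXiv:1910.00979.
\bibitem[DM]{DM} R. Donagi, E. Markman, \emph{Cubics, integrable systems, and Calabi--Yau threefolds}, Israel Math. Conf. Proc. 9 (1996).
\bibitem[EG]{EG} T. Ekedahl, G. van der Geer, \emph{The order of the top Chern class of the Hodge bundle on the moduli space of abelian varieties}, arXiv:math/0302291.
\bibitem[EGS]{EGS} P. Engel, O. de Gaay Fortman, S. Schreieder, \emph{Combinatorics and Hodge theory of degenerations of abelian varieties: a survey of the Mumford construction}, arXiv:2507.15695.
\bibitem[EV]{EV} H. Esnault, E. Viehweg, \emph{Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. 86 (1986).
\bibitem[FWZ]{FWZ} J. Fu, S. Wang, Z. Zheng, \emph{A linear bound for the second Betti number of hyperk\"ahler manifolds}, arXiv:2611.39840.
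\bibitem[Fuj]{Fuj} O. Fujino, \emph{Log canonical inversion of adjunction}, Proc. Japan Acad. Ser. A 100 (2024).
\bibitem[GM]{GM} M. Groechenig, M. McBreen, \emph{Hypertoric Hitchin systems and Kirchhoff polynomials}, arXiv preprint (2020).
\bibitem[Gwe]{Gwe} T. Gwena, \emph{Degenerations of cubic threefolds and matroids}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge, 2010.
\bibitem[Hwa]{Hwa} J.-M. Hwang, \emph{Base manifolds for fibrations of projective irreducible symplectic manifolds}, Invent. Math. 174 (2008).
\bibitem[HO09]{HO09} J.-M. Hwang, K. Oguiso, \emph{Characteristic foliation on the discriminantal hypersurface of a holomorphic Lagrangian fibration}, arXiv:0710.2376.
\bibitem[HO10]{HO10} J.-M. Hwang, K. Oguiso, \emph{Local structure of principally polarized stable Lagrangian fibrations}, arXiv:1007.2043.
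\bibitem[Ill]{Ill} L. Illusie, \emph{R\'eduction semi-stable et d\'ecomposition de complexes de de Rham \`a coefficients}, Duke Math. J. 60 (1990).
\bibitem[Kaw]{Kaw} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).
\bibitem[Kim]{Kim} Y.-J. Kim, \emph{Kodaira-type classification of singular fibers of some minimal abelian fibrations}, arXiv:2603.02347.
\bibitem[KOS]{KOS} Y.-J. Kim, K. Oguiso, E. Shinder, \emph{Obstructions for codimension one multiple fibers of Lagrangian and Calabi--Yau fibrations}, arXiv:2608.10102.
\bibitem[Kod]{Kod} K. Kodaira, \emph{On compact analytic surfaces II, III}, Ann. of Math. 77, 78 (1963).
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{N\'eron models, minimal models, and birational group actions}, arXiv:2502.13800.
\bibitem[Lan]{Lan} A. Langer, \emph{Chern classes of reflexive sheaves on normal surfaces}, Math. Z. 235 (2000).
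\bibitem[Mat00]{Mat00} D. Matsushita, \emph{Equidimensionality of complex Lagrangian fibrations}, arXiv:math/9911166.
\bibitem[Mat01]{Mat01} D. Matsushita, \emph{On singular fibres of complex Lagrangian fibrations}, arXiv:math/9911164.
\bibitem[Moo]{Moo} B. Moonen, \emph{A remark on the paper of Deninger and Murre}, arXiv:2407.05837.
\bibitem[Mum]{Mum} D. Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. 24 (1972).
\bibitem[OAI]{OAI} OpenAI, \emph{Projective-space bases of Lagrangian fibrations}, preprint (2026), github.com/openai/math.
\bibitem[Sac]{Sac} G. Sacc\`a, \emph{Birational geometry of the intermediate Jacobian fibration of a cubic fourfold}, Geom. Topol. 27 (2023).
\bibitem[Saw08]{Saw08} J. Sawon, \emph{On the discriminant locus of a Lagrangian fibration}, arXiv:math/0607558.
\bibitem[Saw19]{Saw19} J. Sawon, \emph{Singular fibres of very general Lagrangian fibrations}, arXiv:1905.03386.
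\bibitem[Schm]{Schm} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[Schw]{Sch} M. Schwald, \emph{Fujiki relations and fibrations of irreducible symplectic varieties}, arXiv:1701.09069.
\bibitem[Sko]{Sko} H. Skoda, \emph{Sous-ensembles analytiques d'ordre fini ou infini dans $\C^n$}, Bull. Soc. Math. France 100 (1972).
\bibitem[Tak]{Tak} K. Takegoshi, \emph{Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper K\"ahler morphisms}, Math. Ann. 303 (1995).
\bibitem[Wah]{Wah} J. Wahl, \emph{Second Chern class and Riemann--Roch for vector bundles on resolutions of surface singularities}, Math. Ann. 295 (1993).
\end{thebibliography}
\end{document}
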